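# The Bisognano–Wichmann theorem, PCT and the averaged null energy condition from relative Cauchy evolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a causal, locally covariant quantum field theory that obeys the time-slice axiom and has a vacuum on four-dimensional Minkowski space. Assume that the vacuum expectation values of its relative Cauchy evolution are differentiable in the metric. We prove that the vacuum has the Bisognano–Wichmann property, wedge duality and PCT symmetry. We also prove the averaged null energy condition and compute the modular groups of null-deformed wedges. No generating Wightman fields, particle structure, conformal symmetry, duality or split property are assumed.

## 1. Introduction

Brunetti, Fredenhagen and Verch [1] describe a quantum field theory as a functor on globally hyperbolic spacetimes. Its response to a change of metric is the relative Cauchy evolution, whose derivative they interpret as the stress tensor. They also suggest that the framework could support a PCT theorem. We show that the existence of this derivative in the vacuum settles two problems of algebraic quantum field theory.

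**The Bisognano–Wichmann property and PCT.** The Bisognano–Wichmann (BW) property says that the modular group of a wedge algebra in the vacuum is the group of boosts. It is the exact form of the Unruh effect. Guido and Longo [2] showed that it implies the PCT and spin-statistics theorems. The main known cases are:

- finite-component Wightman fields (Bisognano and Wichmann [3]);
- conformal nets (Brunetti, Guido and Longo [4]; see [5] for a Lie-theoretic extension);
- classes of asymptotically complete theories, massive (Mund [6]) and massless (Dybalski and Morinelli [7]).

Borchers [8] determined the action of the modular group on translations, which gives a PCT theorem in two dimensions. Other criteria start from wedge duality or from conditions on the Poincaré representation [9, 10]. The Haag–Kastler axioms alone do not imply BW [10], and a general derivation from natural assumptions has been missing [2, 7]. In the locally covariant setting, Verch's spin-statistics theorem [11] assumes Wightman fields, and Hollands' PCT theorem [12] assumes an operator product expansion.

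**The averaged null energy condition (ANEC).** The ANEC is known rigorously for free fields [13] and for massive theories in two dimensions [14]. For general theories in four dimensions there are physics derivations by Faulkner, Leigh, Parrikar and Wang [15] and by Hartman, Kundu and Tajdini [16].

Casini, Testé and Torroba [17] derived the related formula for modular Hamiltonians of null cuts, also at the physics level of rigour. It was proved for the free scalar field in [18]. The proofs of the quantum null energy condition in [19, 20] take the resulting half-sided modular inclusions as an assumption.

**What is new.** Theorems A and B prove BW, wedge duality, PCT, the ANEC and the null-cut formula in four dimensions. They use the axioms of [1], a vacuum, and one differentiability hypothesis, (T) below.

## 2. Setting and results

Put $u=x^0-x^1$, $v=x^0+x^1$ and $y=(x^2,x^3)$, so that $\eta=du\,dv-dy^2$. Let $e_1$ be the unit vector along $x^1$, and set
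$$W=\{u<0<v\},\qquad W'=-W,\qquad \Lambda_t(u,v,y)=(e^{2\pi t}u,e^{-2\pi t}v,y).$$
A wedge is a Poincaré image of $W$. We write $\mathcal J(K)$ for the union of the causal future and past of $K$. Inner products are antilinear in the first argument.

### Relative Cauchy evolution

Let $\mathscr A$ be a causal, locally covariant theory obeying the time-slice axiom [1, Def. 2.1], and put $\mathfrak A=\mathscr A(\mathbb R^4,\eta)$. A *region* is a nonempty, open, connected, causally convex set. For a region $F$ of $(\mathbb R^4,g)$, let $\mathscr A_g(F)$ be the image of its algebra in $\mathscr A(\mathbb R^4,g)$. We omit $g$ when $g=\eta$.

We use the time-slice axiom in this form.

**(TS)** Let $F$ be an open, causally convex subset of a region $G$. If every inextendible causal curve in $G$ meets $F$, then $F$ is a region and $\mathscr A_g(F)=\mathscr A_g(G)$.

Indeed, every Cauchy surface of $F$ is then a Cauchy surface of $G$.

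Let $g$ be globally hyperbolic and equal to $\eta$ outside a compact set $K$. An *out-region* is an open future set that is disjoint from $K$ and meets every inextendible causal curve. *In-regions* are the corresponding past sets. Identifying the two spacetimes on an out-region or an in-region gives isomorphisms $\iota^\pm:\mathfrak A\to\mathscr A(\mathbb R^4,g)$. They do not depend on the choice, because each class of regions is closed under finite intersections. The relative Cauchy evolution is
$$\beta_g=(\iota^-)^{-1}\iota^+ .$$

A *variation* is a smooth family of metrics $g_s$ with $g_0=\eta$, all equal to $\eta$ outside one compact set, called its support. Its tangent is $h=\partial_sg_s|_{s=0}$. For small $s$ the light cones are uniformly close to those of $\eta$, so $g_s$ is globally hyperbolic. We need three standard facts.

**(R1)** The map $g\mapsto\beta_g$ is Poincaré covariant, and $\beta_{\phi^*\eta}=\mathrm{id}$ for compactly supported diffeomorphisms $\phi$. This is functoriality; see [1, Prop. 4.1].

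**(R2)** If $K\subset W$, then $\beta_g$ fixes $\mathscr A(F)$ pointwise for $F\subset W'$. Indeed, for large $t_0$, the wedge $W'$ lies in both the out-region $\{u>0\}\cup\{x^0>t_0\}$ and the in-region $\{v<0\}\cup\{x^0<-t_0\}$.

**(R3)** If variations $g_s$ and $g'_r$ are supported in $W$ and $W'$, then $\beta_{g_s}$ and $\beta_{g'_r}$ commute for small $s,r$.

To see this, take $\epsilon$ small. The hyperplane $\epsilon u+v/\epsilon=0$ has the first support in its future and the second in its past. Identifying algebras through a thin slab around it gives $\beta_{g_s+g_r'-\eta}=\beta_{g_r'}\beta_{g_s}$. The hyperplane $u/\epsilon+\epsilon v=0$ gives the opposite order.

### Hypotheses

Let $\omega$ be a state on $\mathfrak A$, invariant under $\mathcal P_+^\uparrow$, with GNS data $(\mathcal H,\pi,\Omega,U)$. For an open set $\mathcal U$, let $\mathcal R(\mathcal U)$ be the von Neumann algebra generated by all $\pi(\mathscr A(F))$, where $F$ is a bounded region with closure in $\mathcal U$.

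**(V)** $U$ is strongly continuous and has positive energy. The vector $\Omega$ is cyclic for $\mathcal R(\mathbb R^4)$ and spans the translation-invariant vectors.

As usual, it follows that $\mathcal R(\mathbb R^4)=B(\mathcal H)$, so $\omega$ is pure. It also follows that $\Omega$ is cyclic for the algebras of wedges and spacelike cones.

**(T)** For each $A\in\mathfrak A$ there is a tensor distribution $h\mapsto\tau_h(A)$ such that, for every variation,
$$\frac{d}{ds}\,\omega(\beta_{g_s}A)\Big|_{s=0}=\tau_h(A).$$

In [1, §4.1], differentiability is assumed for a dense set of vectors and a dense subalgebra. Hypothesis (T) asks for it only in the vacuum, but for all observables. By uniform boundedness, (T) is equivalent to the same statement on a norm-dense subalgebra together with
$$\|\omega\circ\beta_{g_s}-\omega\|=O(s).\tag{1}$$
Thus a perturbation of size $s$ excites the vacuum with probability $O(s^2)$. The model case is the massive Klein–Gordon field, whose scattering operator exists [21] and depends smoothly on $s$ on a dense domain [22].

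By Lemma 1, for small $s$ there is a unique unitary $S_g$, $g=g_s$, with
$$\pi(\beta_gA)=S_g^*\pi(A)S_g,\qquad\langle\Omega,S_g\Omega\rangle>0 .$$
We define the stress tensor by $\langle\xi,T(h)\xi\rangle=-i\partial_s\langle\xi,S_{\eta+sh}\xi\rangle|_{s=0}$ whenever this derivative exists. In conventional notation,
$$T(-\kappa\,du^2)=\int\kappa\,T_{vv}\,du\,dv\,d^2y .$$

### Results

**Theorem A.** *Assume (V) and (T). Let $\Delta,J$ be the modular objects of $(\mathcal R(W),\Omega)$. Then*
$$\Delta^{it}=U(\Lambda_t),\qquad \mathcal R(W)'=\mathcal R(W').$$
*There is an antiunitary involution $\Theta$ fixing $\Omega$ such that*
$$\Theta U(x,\Lambda)\Theta=U(-x,\Lambda),\qquad\Theta\mathcal R(W_1)\Theta=\mathcal R(-W_1)$$
*for all wedges $W_1$. Hence $\Theta$ is a PCT operator for the dual net $O\mapsto\bigcap_{W_1\supset O}\mathcal R(W_1)$.*

For real $\sigma\in\mathbb R+C_c^\infty(\mathbb R^2)$, define the deformed wedge
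$$W[\sigma]=\{u<0,\ \ v+|y-y'|^2/|u|>\sigma(y')\ \text{ for all }y'\}.$$
Its edge is the cut $\{u=0,\ v=\sigma(y)\}$, and $W[0]=W$. Write $U_c=U(c\,\partial_v)=e^{icP}$, where $P\ge0$.

Fix $0\le f\in C_c^\infty((0,1))$ with $\int f=1$. Fix $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For real $\gamma\in C_c^\infty(\mathbb R^2)$ put
$$\kappa_s^\gamma=s^{-1}f(u/s)\,\chi(sv)\,\gamma(y).$$
This tends to $\delta(u)\gamma(y)$ as $s\downarrow0$.

**Theorem B.** *Assume (V) and (T). There are self-adjoint operators $E(\gamma)$, linear in $\gamma$, which commute strongly with each other and with $P$, and have the following properties.*

1. *$S_{\eta-\kappa_s^\gamma du^2}\to e^{iE(\gamma)}$ strongly as $s\downarrow0$.*
2. *There is a common core $\mathcal D$ on which $E(\gamma)$ is the averaged null energy:*
$$\langle\zeta,E(\gamma)\zeta\rangle=\lim_{s\downarrow0}\langle\zeta,T(-\kappa_s^\gamma du^2)\zeta\rangle,\qquad\zeta\in\mathcal D .$$
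*All these expectation values exist.*
3. *If $\gamma\ge0$, then $0\le E(\gamma)\le(\max\gamma)P$.*
4. *$e^{iE(\gamma)}\mathcal R(W[\sigma])e^{-iE(\gamma)}=\mathcal R(W[\sigma+\gamma])$. The modular group of $\mathcal R(W[\gamma])$ is*
$$\Delta_\gamma^{it}=e^{i(1-e^{-2\pi t})E(\gamma)}\,U(\Lambda_t).$$
*For $\gamma_1\le\gamma_2$, the inclusion $\mathcal R(W[\gamma_2])\subset\mathcal R(W[\gamma_1])$ is half-sided modular.*

Statements 2 and 3 are the ANEC. Statement 4 is the exponentiated form of $\log\Delta_\gamma=\log\Delta+2\pi E(\gamma)$, the formula of [17].

### Quoted results

Besides basic modular theory, we use four theorems.

**(Q1)** [8] For a translation-covariant, isotonous family of wedge algebras with positive energy and a cyclic, separating vacuum, the modular objects of $W$ satisfy
$$\Delta^{it}U(x)\Delta^{-it}=U(\Lambda_tx),\qquad JU(x)J=U(jx),$$
where $j(u,v,y)=(-u,-v,y)$.

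**(Q2)** [3] Consider a hermitian generalized free Wightman tensor field. The one-particle vectors of real test tensors supported in $W$ span a standard real subspace. Its modular group is $U(\Lambda_t)$, and its symplectic complement is the subspace for $W'$.

**(Q3)** [2] Suppose a local Poincaré covariant net has the BW property and $\Omega$ is cyclic for spacelike cones. Then $JU(L)J=U(jLj)$ for all $L\in\mathcal P_+^\uparrow$.

**(Q4)** [23] Let $\Omega$ be cyclic and separating for $\mathcal N\subset\mathcal M$. Suppose the inclusion is half-sided modular, that is, $\Delta_{\mathcal M}^{-it}\mathcal N\Delta_{\mathcal M}^{it}\subset\mathcal N$ for $t\ge0$. Then $\Delta_{\mathcal N}^{it}\Delta_{\mathcal M}^{-it}=e^{i(1-e^{-2\pi t})Q}$ with $Q\ge0$.

## 3. The stress tensor applied to the vacuum

Write $S_s=S_{g_s}$.

**Lemma 1.** *For each variation, $S_s$ exists for small $s$, satisfies $\|(S_s-1)\Omega\|=O(s)$, and tends strongly to $1$. There are weak limits*
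$$s^{-1}(S_s-1)\Omega\to i\Psi_h,\qquad s^{-1}(S_s^*-1)\Omega\to-i\Psi_h .$$
*The map $h\mapsto\Psi_h\in\Omega^\perp$ is real-linear, continuous and Poincaré covariant. It vanishes on $\mathcal L_X\eta$ for compactly supported vector fields $X$.*

*Proof.* Pure states at distance less than $2$ are unitarily equivalent [24]. So (1) gives $S_s$, with $\|(S_s-1)\Omega\|\le\|\omega\circ\beta_{g_s}-\omega\|$ and $1-\langle\Omega,S_s\Omega\rangle=O(s^2)$. By (R2), $S_s$ commutes with a wedge algebra. Since $\Omega$ is cyclic for that algebra, $S_s\to1$ strongly.

Any weak cluster point $i\Psi$ of $s^{-1}(S_s-1)\Omega$ is orthogonal to $\Omega$ and satisfies
$$\tau_h(A)=i\langle\Omega,A\Psi\rangle-i\langle\Psi,A\Omega\rangle ,\tag{2}$$
where we omit $\pi$. By irreducibility this determines $\Psi=\Psi_h$, linearly in $h$. The second limit follows from $S_s^*-1=-S_s^*(S_s-1)$. Continuity follows from (2) and the closed graph theorem. The remaining claims follow from (R1). ∎

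We use (2) to define the conserved distribution $\tau(A)$ for every $A\in B(\mathcal H)$, and we write $\omega(A)=\langle\Omega,A\Omega\rangle$. Let $\mathcal H_T$ be the closed complex span of all $\Psi_h$. Let $\mathsf H_T(W)$ be the closure of $\{\Psi_h:\operatorname{supp}h\subset W\}$, and define $\mathsf H_T(W')$ likewise.

**Lemma 2.**

(a) *$\operatorname{Im}\langle\Psi_h,\Psi_k\rangle=0$ if the supports of $h$ and $k$ are spacelike separated.*

(b) *$\mathsf H_T(W)$ is standard in $\mathcal H_T$, with modular group $U(\Lambda_t)$ and symplectic complement $\mathsf H_T(W')$.*

(c) *$\|\Psi_{h(\cdot/R)}\|=O(R)$ as $R\to\infty$.*

(d) *No nonzero vector of $\mathcal H_T$ is invariant under translations in $y$.*

*Proof.* We recall the Källén–Lehmann representation of a conserved symmetric tensor. By the Bochner–Schwartz theorem, $\langle\Psi_h,\Psi_k\rangle$ is given by a positive, tempered, covariant matrix measure on the forward cone. By (V) it has no atom at $0$. On each mass shell its density at $p$ is a positive form on symmetric tensors. This form is invariant under the little group and vanishes on the tensors $p\otimes\xi+\xi\otimes p$.

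For $m>0$, the quotient by these tensors contains spin $0$ and spin $2$ once each, so Schur's lemma applies. For $m=0$, the null rotations act unitarily and unipotently modulo the kernel of the form, hence trivially. The only tensors they fix are combinations of $p^\mu p^\nu$ and $\eta^{\mu\nu}$, and conservation excludes the second.

With $\Pi^{\mu\nu}=p^\mu p^\nu-p^2\eta^{\mu\nu}$, we therefore have
$$\langle\Psi_h,\Psi_k\rangle=\sum_{l=0,2}\int d\rho_l(m)\int_{p^2=m^2}\frac{d^3p}{p^0}\;\Pi_l^{\mu\nu\alpha\beta}(p)\,\overline{\hat h_{\mu\nu}(p)}\,\hat k_{\alpha\beta}(p).$$
Here $\Pi_0=\Pi^{\mu\nu}\Pi^{\alpha\beta}$, $\Pi_2=\Pi^{\mu\alpha}\Pi^{\nu\beta}-\frac13\Pi_0$, and the $\rho_l$ are positive tempered measures on $[0,\infty)$.

The polynomials $\Pi_l$ are real, even and symmetric under exchange of the two index pairs. So this is the two-point function of a local generalized free field. This gives (a), and (Q2) gives (b). For (c), substitute $p\to p/R$. For $R\geq1$ and large $N$,
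$$\|\Psi_{h(\cdot/R)}\|^2\le C_NR^{8-4-2}\sum_l\int(1+Rm)^{-N}d\rho_l(m)=O(R^2).$$
Finally, the plane $p_y=0$ has measure zero on every shell, which gives (d). ∎

## 4. Proof of Theorem A

Following Borchers, we study the unitary $Z$ by which the modular group differs from the boosts. We show that $Z$ fixes every $\Psi_h$. A Ward identity then forces $Z$ to commute with the Lorentz group.

### 4.1 Enlarging the wedge algebras

We do not yet know that $S_s$ belongs to a wedge algebra, so we first enlarge these algebras.

Given a variation and $t\in\mathbb R$, call any weak-operator cluster point $w_t$ of $(S_{t/n})^n$, $n\to\infty$, a *limit operator*. For a wedge $W_1$, let $\mathcal M(W_1)$ be the von Neumann algebra generated by $\mathcal R(W_1)$ and all limit operators of variations supported in $W_1$. This family is isotonous and Poincaré covariant.

**Lemma 3.**

(a) *For any choice of limit operators, $t^{-1}(w_t-1)\Omega\to i\Psi_h$ and $t^{-1}(w_t^*-1)\Omega\to-i\Psi_h$ weakly as $t\to0$.*

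(b) *$\mathcal M(W)$ commutes with $\mathcal M(W')$.*

*Proof.* (a) Put $S=S_{t/n}$. For $|k|\le n$ we have $\|(S^k-1)\Omega\|\le C|t|$. Let $B\in\mathcal R(W_1')$, where the wedge $W_1$ contains the support. Since $B$ commutes with $S$,
$$\langle B\Omega,(S^n-1)\Omega\rangle=\sum_{k=0}^{n-1}\langle BS^{-k}\Omega,(S-1)\Omega\rangle=n\langle B\Omega,(S-1)\Omega\rangle+O(t^2),$$
uniformly in $n$. Hence $\langle B\Omega,(w_t-1)\Omega\rangle=it\langle B\Omega,\Psi_h\rangle+O(t^2)$. The vectors $B\Omega$ are dense and $\|(w_t-1)\Omega\|\le C|t|$, so the first limit follows. The adjoint is treated in the same way.

(b) By (R2) it suffices to compare limit operators. Let $S_s$ and $S'_r$ come from variations supported in $W$ and $W'$, with tangents $h$ and $k$. By (R3) and irreducibility, $S_sS'_r=e^{i\varphi(s,r)}S_r'S_s$ with $|\varphi|\le\pi$. Taking vacuum expectation values gives
$$(e^{i\varphi}-1)\,\omega(S_r'S_s)=\langle(S_s^*-1)\Omega,(S_r'-1)\Omega\rangle-\langle(S_r'^*-1)\Omega,(S_s-1)\Omega\rangle .$$

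Divide by $r$ and let $r\to0$. This shows that $\varphi_1(s)=\lim_{r\to0}\varphi(s,r)/r$ exists. Then divide by $s$ and let $s\to0$. By Lemma 2(a),
$$\varphi_1(s)/s\to-2\operatorname{Im}\langle\Psi_h,\Psi_k\rangle=0 .$$
Every limit operator $w'_r$ of the second variation satisfies $S_sw_r'=e^{ir\varphi_1(s)}w_r'S_s$. Since $n\varphi_1(t/n)\to0$, every $w_t$ commutes with $w'_r$ and with $w_r'^*$. ∎

Thus $\Omega$ is cyclic and separating for $\mathcal M(W)$. For the rest of this section, $\Delta$ denotes its modular operator. Put
$$Z_t=\Delta^{it}U(\Lambda_{-t}).$$
The two factors commute, so $Z_t$ is a unitary group fixing $\Omega$. By (Q1) it commutes with translations. It therefore normalizes every $\mathcal M(W+x)$.

Let $\mathsf H=\overline{\mathcal M(W)_{\rm sa}\Omega}$, and let $e$ be the projection onto $\mathcal H_T$. Lemma 3, applied to $(w_t-w_t^*)/2it$, gives $\mathsf H_T(W)\subset\mathsf H$ and $\mathsf H_T(W')\subset\mathsf H'$. So $e\mathsf H$ is symplectically orthogonal to $\mathsf H_T(W')$. By Lemma 2(b),
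$$e\mathsf H=\mathsf H_T(W)\subset\mathsf H .$$
Hence $\Delta$ restricts on $\mathcal H_T$ to the modular operator of $\mathsf H_T(W)$, and $Z_t\Psi_h=\Psi_h$. By (2),
$$\tau(Z_tCZ_t^{-1})=\tau(C)\qquad\text{for all }C\in B(\mathcal H).\tag{3}$$

### 4.2 The Ward identity

Write $\alpha_L=\operatorname{Ad}U(L)$, and call $A$ *smooth* if $L\mapsto\alpha_L(A)$ is smooth in norm. Let $X$ be a Killing field with flow $L_s$. Put $U(L_s)=e^{isG}$ and $\delta_XA=\partial_s\alpha_{L_s}(A)|_{s=0}$.

For $\delta>0$, let $\theta$ be a smooth function of $x^0$ that equals $0$ for $x^0\le-\delta/2$ and $1$ for $x^0\ge\delta/2$. For a double cone $O$ with base in $\{x^0=0\}$, let $O^r$ be the concentric double cone whose radius is larger by $r$.

**Lemma 4.** *Suppose the closure of $O^{6\delta}$ lies in a wedge $W_1$. Let $A\in\mathcal R(O)$ be smooth and let $Y\in\mathcal M(W_1)'$.*

(a) *$\tau(YA)$ vanishes on $W_1\setminus\mathcal J(\overline O)$.*

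(b) *If $\psi\in C_c^\infty(W_1)$ equals $1$ on $O^{6\delta}$ and $h=\psi\,\mathcal L_{\theta X}\eta$, then $\tau_h(YA)=\omega(Y\delta_XA)$.*

*Proof.* (a) A point of $W_1\setminus\mathcal J(\overline O)$ lies in some wedge $W_2$ with $O\subset W_2'$. If $h$ is supported in $W_1\cap W_2$, the limit operators of $\eta+sh$ commute with $YA$. Differentiate $\omega(w_tYA)=\omega(YAw_t)$ using Lemma 3(a).

(b) Let $\phi_s$ be the flow of $\theta X$, and put $g_s=\eta+\psi(\phi_s^*\eta-\eta)$. This variation has tangent $h$.

For small $s$, the map $\phi_s^{-1}$ embeds $(O^{5\delta},\eta)$ isometrically into $(\mathbb R^4,g_s)$. Its image is causally convex. Indeed, the light cones converge uniformly, so a $g_s$-causal curve between points of the image stays in $O^{6\delta}$, where $g_s=\phi_s^*\eta$.

Let $D^\pm\subset O^{5\delta}$ be the time translates of $O^{3\delta}$ by $\pm2\delta$. Both contain $O^\delta$. Put $F^\pm=D^\pm\cap\{\pm x^0>\delta\}$. By (TS), $\mathscr A(O^\delta)\subset\mathscr A(F^\pm)$.

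On $F^-$ the embedding is the identity, with image in an in-region. On $F^+$ it is $L_{-s}$, with image in an out-region. Functoriality gives $\iota^-=\iota^+\circ\mathscr A(L_{-s})$ on $\mathscr A(O^\delta)$. Thus $\operatorname{Ad}S_s=\alpha_{L_{-s}}$ on $\mathcal R(O^\delta)$.

Iterating, we get $w_tA=\alpha_{L_{-t}}(A)w_t$ for small $t$. Since $Y$ commutes with $w_t$,
$$\langle w_t^*\Omega,YA\Omega\rangle=\langle\Omega,Y\alpha_{L_{-t}}(A)w_t\Omega\rangle .$$
Differentiate at $t=0$ and use (2). ∎

### 4.3 $Z_t$ commutes with the Lorentz group

Fix $Z=Z_t$ and $b\in\mathbb R^2$. Take the null rotation field and its metric dual,
$$X=2(b\cdot y)\,\partial_v+u\,b\cdot\partial_y,\qquad X^\flat=(b\cdot y)\,du-u\,b\cdot dy .$$
Let $A\in\mathcal R(O_A)$ and $B\in\mathcal R(O_B)$ be smooth. Here $O_A$ and $O_B$ are double cones based on $\{x^0=0\}$, with closures in $W$ and $W'$ respectively.

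Put $W_1=W-ae_1$ and $W_2=W'+ae_1$. Choose $a>0$ so small that $\overline{O_B}\subset W_1'$ and $\overline{O_A}\subset W_2'$. Since $Z$ normalizes each $\mathcal M(W+x)$,
$$Z^{-1}BZ\in\mathcal M(W_1)',\qquad ZAZ^{-1}\in\mathcal M(W_2)'.$$

Put $C=(Z^{-1}BZ)A$. By (3), $\tau(C)=\tau((ZAZ^{-1})B)$. We can therefore apply Lemma 4 to the same distribution in both $W_1$ and $W_2$. Part (a) gives
$$\operatorname{supp}\tau(C)\subset\mathcal J(\overline{O_A}\cup\overline{O_B})\cup\{u,v\ge a\}\cup\{u,v\le-a\}.\tag{4}$$

Take $\delta<a$ small. By (4), the supports of $\tau(C)$ and $\mathcal L_{\theta X}\eta$ meet in a compact set. So their pairing $q$, the total charge, is defined. That compact set has one part near $O_A$ and one near $O_B$. Apply part (b) to each, with cutoffs supported in $W$ and $W'$:
$$\begin{aligned}q&=\omega(Z^{-1}BZ\,\delta_XA)+\omega(\delta_XB\,ZAZ^{-1})\\&=i\langle B^*\Omega,ZGA\Omega\rangle-i\langle GB^*\Omega,ZA\Omega\rangle .\end{aligned}\tag{5}$$

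**The charge vanishes.** For $R\ge1$ put $D_R(u,v,y)=(u,v/R^2,y/R)$ and $\theta_R=\theta\circ D_R$. The map $D_R$ is a boost composed with the dilation by $1/R$, so it preserves causal relations.

The support of $\theta_R-\theta$ meets the set in (4) compactly. By conservation, $q$ is therefore also the pairing of $\tau(C)$ with $\mathcal L_{\theta_RX}\eta$.

Choose a compact set $K_0$ containing $D_R(\overline{O_A}\cup\overline{O_B})$ for all $R\ge1$. Choose $\psi_0\in C_c^\infty(\mathbb R^4)$ equal to $1$ near $\mathcal J(K_0)\cap\{|x^0|\le\delta\}$. Then
$$q=\tau_{k_R}(C),\qquad k_R=(\psi_0\circ D_R)\,\mathcal L_{\theta_RX}\eta .$$

We have $\mathcal L_{\theta X}\eta=d\theta\otimes X^\flat+X^\flat\otimes d\theta$ and $D_R^*X^\flat=X^\flat/R$. So $k_R=R\,D_R^*k_1$, which is a boost of $R^{-1}k_1(\cdot/R)$. Lemma 2(c) gives
$$\|\Psi_{k_R}\|=O(1),\qquad\|\Psi_{\partial_yk_R}\|=O(1/R).$$
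Every weak cluster point of $\Psi_{k_R}$ is thus invariant under translations in $y$. By Lemma 2(d), $\Psi_{k_R}\to0$ weakly. Hence $q=0$.

**Removing the restriction on $A$ and $B$.** Let $A$ be any smooth local operator, and replace it by $\alpha_x(A)$ in the last line of (5). The operator $U(x)^*GU(x)-G$ is a combination of translation generators that depends linearly on $x$. By positivity of the energy, we obtain the boundary value of a function holomorphic in the forward tube. It vanishes on an open set of $x$, so it vanishes identically. The same argument applies to $B$.

The vectors $A\Omega$, with $A$ smooth and local, form a dense $U$-invariant subspace of the domain of $G$. They are therefore a core for $G$, and $Z$ commutes with $e^{isG}$.

The argument also works with $u$ and $v$ exchanged in $X$ and $D_R$. These two families of null rotations generate $\mathcal L_+^\uparrow$. So $Z_t$ commutes with the Lorentz group.

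### 4.4 Conclusion

This step follows an idea of Morinelli [10]. A rotation by $\pi$ maps $W$ to $W'$, conjugates $\Lambda_t$ to $\Lambda_{-t}$, and commutes with $Z_t$. The modular group of $\mathcal M(W')'$ is therefore
$$\Delta_1^{it}=Z_{-t}U(\Lambda_t).$$
It commutes with the group $\Delta^{it}=Z_tU(\Lambda_t)$.

Since $\mathcal M(W)\subset\mathcal M(W')'$, one Tomita operator extends the other. So $\|\Delta_1^{1/2}\xi\|=\|\Delta^{1/2}\xi\|$ on the domain of $\Delta^{1/2}$. The joint spectral theorem gives $\Delta_1=\Delta$, and hence $Z_t=1$.

The subalgebra $\mathcal R(W)$ of $\mathcal M(W')'$ is now invariant under the modular group and has $\Omega$ as a cyclic vector. By Takesaki's theorem,
$$\mathcal R(W)=\mathcal M(W)=\mathcal M(W')'.$$
By covariance $\mathcal M(W')=\mathcal R(W')$. This proves BW and wedge duality.

Finally put $\Theta=JU(r)$, where $r$ is the rotation by $\pi$ about the $x^1$ axis. Its stated properties follow from (Q3), covariance and $J\mathcal R(W)J=\mathcal R(-W)$. ∎

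## 5. Proof of Theorem B

From now on $\Delta^{it}=U(\Lambda_t)$. Put
$$h_\gamma=-f(u)\chi(v)\gamma(y)\,du^2,\qquad S_s=S_{\eta+sh_\gamma},\qquad e^{-2\pi t_s}=s .$$
By (R1),
$$V_s:=S_{\eta-\kappa_s^\gamma du^2}=\Delta^{-it_s}S_s\Delta^{it_s}.$$
So this approximate shock wave is a small perturbation viewed from a highly boosted frame. In particular $V_s\Omega\to\Omega$ and $V_s^*\Omega\to\Omega$ in norm. Throughout, $c\ge\|\gamma\|_\infty$ is a constant.

The description of shock-wave scattering as a null shift goes back to 't Hooft [25]. The use of causality and analyticity to obtain positivity comes from [16] and from the chaos bound [26].

### 5.1 The time delay

**Lemma 5.**

(a) *For small $s>0$, $\operatorname{Ad}(U_cV_s)$ maps $\mathcal R(W)$ into $\mathcal R(W+3s\partial_u)$.*

(b) *Fix $\sigma$ and $\epsilon>0$. For small $s>0$, $\operatorname{Ad}V_s$ maps $\mathcal R(W[\sigma+\epsilon])$ into $\mathcal R(W[\sigma+\gamma]+3s\partial_u)$.*

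*Proof.* Write $\kappa=\kappa_s^\gamma$ and $g=du\,(dv-\kappa\,du)-dy^2$. The function $\vartheta=u/s+sv$ is a Cauchy time function for $g$. Let $F$ be a bounded region with closure in $\{u<0\}$. For large $\vartheta_0$, put
$$F_1=I_g^+(F)\cap\{u<2s,\ \vartheta<\vartheta_0+1\},\qquad F_2=F_1\cap\big(\{u>s\}\cup\{\vartheta>\vartheta_0\}\big).$$
By (TS), $\mathscr A_g(F)\subset\mathscr A_g(F_1)=\mathscr A_g(F_2)$. The set $F$ lies in an in-region, and $F_2$ is bounded and lies in an out-region. So $\operatorname{Ad}V_s$ maps $\pi(\mathscr A(F))$ into $\pi(\mathscr A(F_2))$. It remains to locate $\overline{F_2}$.

Along future-directed causal curves,
$$du\ge0,\qquad dv-\kappa\,du\ge0,\qquad|dy|^2\le du\,(dv-\kappa\,du).\tag{6}$$
Let $f_1(u)=\int_{-\infty}^{u/s}f$. By (6), $v+cf_1(u)$ is nondecreasing. If $\overline F\subset W$, it follows that $\overline{F_2}\subset\{u\le2s,\ v>-c\}$. This proves (a).

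For (b), let $\overline F\subset W[\sigma+\epsilon]$. Put $\ell=\|\nabla\sigma\|_\infty+\|\nabla\gamma\|_\infty$ and
$$\varphi=v-\sigma(y)-f_1(u)\gamma(y)+\ell^2u .$$
By (6), $\ell|dy|\le(dv-\kappa\,du)+\ell^2du$. Hence $\varphi$ is nondecreasing wherever $\chi(sv)=1$. On the set $\{0\le u\le2s,\ 0\le\varphi\le\epsilon\}$, the coordinate $v$ is bounded independently of $s\le1$. So $\chi(sv)=1$ on this set for small $s$.

A causal curve from $\overline F$ has $\varphi>\epsilon$ when it first reaches $u=0$. It therefore keeps $\varphi\ge\epsilon$ while $u\le2s$. At points of $\overline{F_2}$ with $u\ge s$, we get for every $y'$
$$v+\frac{|y-y'|^2}{3s-u}-(\sigma+\gamma)(y')\ \ge\ \epsilon-2\ell^2s+\frac{|y-y'|^2}{2s}-\ell|y-y'|\ \ge\ \epsilon-\tfrac52\ell^2s .$$
This is positive for small $s$. At the other points of $\overline{F_2}$ we have $\vartheta\ge\vartheta_0$, so $v>\sup(\sigma+\gamma)$ if $\vartheta_0$ is large. This proves (b). ∎

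Put $\mathsf H_\sigma=\overline{\mathcal R(W[\sigma])_{\rm sa}\Omega}$ and $\mathsf H=\mathsf H_0$. Let $V$ be any weak cluster point of $V_s$. Apply the operators in (b) to $\Omega$, let $s\to0$, and then let $\epsilon\to0$. Since closed real subspaces are weakly closed,
$$V\mathsf H_\sigma\subset\mathsf H_{\sigma+\gamma}.\tag{7}$$
The main task is to show that $V$ is unitary.

### 5.2 An additive functional

Let $\mathfrak M$ be the $*$-algebra of smooth operators localized in double cones with closure in $W+3e_1$. Put $\mathcal D=\Delta^{1/4}\mathfrak M\Omega$. Analytic continuation of (Q1) gives
$$\Delta^{1/4}U(3e_1)\xi=e^{-3P^0}\Delta^{1/4}\xi,\qquad\xi\in\mathcal R(W)\Omega,$$
where $P^0$ is the energy. So $\mathcal D$ is a core for $P^0$, and hence for $P$.

Fix $A\in\mathfrak M$ and put
$$A_t=\Delta^{it}A\Delta^{-it},\quad B_t=JA_tJ,\quad\zeta=\Delta^{1/4}A\Omega,\quad\zeta_t=\Delta^{it}\zeta,\quad m=\langle\zeta,P\zeta\rangle .$$
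For bounded $Y$, define
$$F_Y(z)=\langle J\Delta^{iz}A^*\Omega,\,Y\Delta^{iz}A\Omega\rangle,\qquad-\tfrac14\le\operatorname{Im}z\le0 .$$
For $0<\operatorname{Im}z\le\frac14$, define $F_Y(z)$ as the complex conjugate of the same expression at $\bar z$, with $A$ and $A^*$ exchanged.

The function $F_Y$ is bounded, and holomorphic off the real axis. Its boundary values are
$$F_Y(t-\tfrac i4)=\langle\zeta_t,Y\zeta_t\rangle,\qquad F_Y(t+\tfrac i4)=\overline{\langle J\zeta_t,YJ\zeta_t\rangle}.$$
Its jump on the real axis is
$$F_Y(t-i0)-F_Y(t+i0)=\omega(B_tYA_t)-\omega(A_tY^*B_t).\tag{8}$$
If $Y\mathsf H\subset\mathsf H$, the bilinear form $\langle J\,\cdot\,,Y\,\cdot\,\rangle$ is real on $\mathsf H\times\mathsf H$. In that case the jump vanishes.

Let $\mathcal S$ be the semigroup of contractions $X$ with $X\mathsf H\subset\mathsf H$. For any contraction $X$, put
$$\rho_X(t)=\operatorname{Re}\big[F_{1-X}(t-\tfrac i4)+F_{1-X}(t+\tfrac i4)\big]\ge0,\qquad a(X)=2\int_{\mathbb R}e^{-2\pi t}\rho_X(t)\,dt .$$
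Clearly $a(X^*)=a(X)$. If $a(X)=0$ for every $A\in\mathfrak M$, then $X=1$.

**Lemma 6.**

(a) *For $X\in\mathcal S$, $a(X)=\sup_te^{-2\pi t}\operatorname{Re}F_{1-X}(t)$.*

(b) *For contractions, $a(XY)\le2a(X)+2a(Y)$. If $X,Y\in\mathcal S$ and both values are finite, then $a(XY)=a(X)+a(Y)$.*

(c) *Suppose $Q\ge0$, $e^{iQ}\in\mathcal S$ and $\Delta^{-it}Q\Delta^{it}=e^{2\pi t}Q$. Then*
$$F_{1-e^{iQ}}(z)=\langle\zeta,(1-\exp(-e^{2\pi z}Q))\zeta\rangle,\qquad a(e^{iQ})=\langle\zeta,Q\zeta\rangle .$$
*In particular $a(U_c)=cm$.*

*Proof.* (a) The Poisson formula for the strip gives
$$\operatorname{Re}F_{1-X}(t)=\int\frac{\rho_X(t')\,dt'}{\cosh2\pi(t-t')}.$$
As $t\to-\infty$, the function $e^{-2\pi t}/\cosh2\pi(t-t')$ increases to $2e^{-2\pi t'}$.

(b) Put $D=F_{(1-X)(1-Y)}$ and $D_\pm(t)=D(t\pm\frac i4)$. Then $\rho_{XY}=\rho_X+\rho_Y-\operatorname{Re}(D_++D_-)$. Any contraction satisfies $\|(1-Y)\xi\|^2\le2\operatorname{Re}\langle\xi,(1-Y)\xi\rangle$. So $|D_+|+|D_-|\le\rho_X+\rho_Y$, which proves the inequality.

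If $X,Y\in\mathcal S$, then $D$ has no jump. Apply Cauchy's theorem to $e^{-2\pi z-\epsilon z^2}D(z)$ and let $\epsilon\to0$ by dominated convergence. The result is $\int e^{-2\pi t}(D_++D_-)\,dt=0$, which proves additivity.

(c) The two functions agree on $\operatorname{Im}z=-\frac14$, hence everywhere. Now use (a). ∎

### 5.3 The linear response bounds the shock wave

Put $X_s=U_{cs}S_s$ and $F_s=F_{1-X_s}$.

**Lemma 7.** *As $s\downarrow0$, $F_s/s$ converges on $-\frac14<\operatorname{Im}z\le0$ to a function $\Phi_\gamma$. The difference $\Phi_\gamma(z)-cm\,e^{2\pi z}$ is independent of $c$ and linear in $\gamma$. The limit*
$$b(\gamma)=\lim_{t\to\infty}e^{-2\pi(t+z)}\Phi_\gamma(t+z)-cm$$
*exists, is real, and is independent of $z$. Every weak cluster point $V$ of $V_s$ satisfies*
$$a(U_cV)\le cm+b(\gamma).\tag{9}$$

*Proof.* We first check that $X_sA_tX_s^*$ commutes with $B_t$ for all $t$. By (Q1), $B_t$ commutes with $\mathcal R(W+3e^{2\pi t}\partial_u)$.

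- For $t\ge0$, Lemma 5(a), boosted back, gives $X_sA_tX_s^*\in\mathcal R(W+3\partial_u)$.
- For $t\le0$, the operator $A_t\in\mathcal R(W+3\partial_v)$ commutes with $S_s$ by (R2). So $X_sA_tX_s^*\in\mathcal R(W)$.

Put $C_t=B_tX_sA_tX_s^*$. The jump (8) of $F_s$ is then
$$d_s(t)=\langle(X_s-1)\Omega,C_t\Omega\rangle-\langle\Omega,C_t(X_s-1)\Omega\rangle .$$
By Lemma 1 and the smoothness of $A$, we have $\|d_s\|_{C^1}=O(s)$, and $d_s/s$ converges pointwise. Define
$$N_s(z)=\frac1{2\pi i}\int\frac{e^{-(t-z)^2}}{t-z}\,d_s(t)\,dt .$$
Then $|N_s|\le C_0s$ on $|\operatorname{Im}z|\le\frac14$. Also $N_s/s$ converges, including its one-sided values on the real axis.

By Plemelj's formula, $N_s$ cancels the jump of $F_s$. So
$$\Gamma_s=(F_s+N_s)/s+C_0$$
is bounded and holomorphic in the strip. Its real part is nonnegative on the boundary, and therefore everywhere.

For $t\le0$, $S_s$ commutes with $A_t$. Lemmas 1 and 6(c) give
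$$F_s(t)/s\to cm\,e^{2\pi t}-i\langle\Omega,B_tA_t\Psi_{h_\gamma}\rangle .\tag{10}$$
Functions with nonnegative real part form a normal family. Hence $\Gamma_s$ converges locally uniformly to some $\Gamma$, and $\Phi_\gamma$ exists. Linearity and independence of $c$ follow from (10) by uniqueness of analytic continuation.

The variable $w=e^{2\pi z}$ maps the strip onto the right half-plane. For a holomorphic function with nonnegative real part there, the Herglotz representation gives two facts:

- its real part divided by $w$ is nonincreasing for $w>0$;
- the function divided by $w$ tends to a nonnegative constant as $w\to\infty$, the same along every interior ray.

Since $\Gamma-\Phi_\gamma$ is bounded, the second fact gives $b(\gamma)$.

Fix $t$ and $t_0$. For small $s$ we have $t+t_s\ge t_0$, so the first fact gives
$$e^{-2\pi(t+t_s)}\operatorname{Re}\Gamma_s(t+t_s)\le e^{-2\pi t_0}\operatorname{Re}\Gamma_s(t_0).$$
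Since $\Delta^{-it_s}X_s\Delta^{it_s}=U_cV_s$, the left side equals $e^{-2\pi t}\operatorname{Re}F_{1-U_cV_s}(t)+O(s)$. Pass to the cluster point $V$, and then let $t_0\to\infty$. By (7), $U_cV\in\mathcal S$, so Lemma 6(a) gives (9). ∎

### 5.4 Statement 1

Let $\gamma_1+\dots+\gamma_n=0$ and $c\ge\max_i\|\gamma_i\|_\infty$. For each $i$, let $V^{(i)}$ be any weak cluster point belonging to $\gamma_i$. Put
$$Y=U_cV^{(1)}\cdots U_cV^{(n)},\qquad X=U_{nc}^*Y .$$
By (7), $Y\mathsf H\subset\mathsf H_{nc}=U_{nc}\mathsf H$, so $X\in\mathcal S$. By Lemmas 6(b) and 7, $a(X)$ is finite. Additivity of $a$ and linearity of $b$ give
$$ncm+a(X)=a(Y)=\sum_ia(U_cV^{(i)})\le ncm+\sum_ib(\gamma_i)=ncm .$$
Thus $a(X)=0$ for every $A$, so $X=1$. It also follows that equality holds in (9).

For $n=2$, we get $(U_c^*V^{(1)}U_c)V^{(2)}=1$, and the same identity with the indices exchanged. Both contractions are therefore unitary. The two cluster points were chosen independently, so each is unique. Hence $V_s$ converges weakly to a unitary $V_\gamma$, and the convergence is then strong. Since $c$ can be varied, $V_\gamma$ commutes with $P$.

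For $n=3$, we now get $V_\gamma V_{\gamma'}=V_{\gamma+\gamma'}$.

A boost by $\Lambda_t$ replaces $(s,\gamma)$ by $(e^{2\pi t}s,e^{-2\pi t}\gamma)$ in $\kappa_s^\gamma du^2$. Therefore
$$\Delta^{it}V_\gamma\Delta^{-it}=V_{e^{-2\pi t}\gamma}.\tag{11}$$
So the group $r\mapsto V_{r\gamma}$ is strongly continuous for $r>0$, and hence everywhere. Define $E(\gamma)$ by $V_{r\gamma}=e^{irE(\gamma)}$. This proves statement 1, together with linearity and commutativity. Sums of these commuting operators are understood as closures.

### 5.5 Statements 3 and 4

Lemma 5(b) and strong convergence give $V_\gamma\mathcal R(W[\sigma])V_\gamma^*\subset\mathcal R(W[\sigma+\gamma])$. Applying this to $-\gamma$ gives equality. Hence $\Delta_\gamma^{it}=V_\gamma\Delta^{it}V_\gamma^*$, and (11) gives the stated formula.

Suppose $\sigma=c'+\gamma\ge0$ for a constant $c'$, and put $Q=c'P+E(\gamma)$. For $t\ge0$,
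$$\Delta^{-it}\mathcal R(W[\sigma])\Delta^{it}=\mathcal R(W[e^{2\pi t}\sigma])\subset\mathcal R(W[\sigma]).$$
So $\mathcal R(W[\sigma])\subset\mathcal R(W)$ is half-sided modular, with $\Delta_\sigma^{it}\Delta^{-it}=e^{i(1-e^{-2\pi t})Q}$. By (Q4), $Q\ge0$.

Taking $\sigma=\gamma$ and $\sigma=\max\gamma-\gamma$ proves statement 3. Taking $\sigma=\gamma_2-\gamma_1$ and conjugating by $V_{\gamma_1}$ completes statement 4. In general $|E(\gamma)|\le\|\gamma\|_\infty P$, so $\mathcal D$ is a core for $E(\gamma)$.

### 5.6 Statement 2

Equality in (9), together with Lemma 6(c), gives
$$b(\gamma)=\langle\zeta,E(\gamma)\zeta\rangle .$$
It remains to extend Lemma 7 to the line $\operatorname{Im}z=-\frac14$, where $F_s$ is an expectation value.

The Schwarz lemma, applied to $\Gamma_s$, gives
$$|F_s(z)|/s\le\frac{Ce^{2\pi|\operatorname{Re}z|}}{\operatorname{Im}z+\frac14},\qquad-\tfrac14<\operatorname{Im}z\le0,$$
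uniformly in $s$. The function $F_s$ is the diagonal of a sesquilinear form in $A$. Differentiation in $z$ replaces one argument by $\partial_tA_t|_{t=0}\in\mathfrak M$. By polarization, $F_s'$ and $F_s''$ obey bounds of the same form. Integrating twice gives
$$s^{-1}\big|F_s(t-\tfrac i4+i\epsilon)-F_s(t-\tfrac i4)\big|\le Ce^{2\pi|t|}\,\epsilon\,(1+|\log\epsilon|).$$
So the convergence, linearity and asymptotics in Lemma 7 persist on the line.

On that line,
$$F_s(t-\tfrac i4)=\langle\zeta_t,(1-U_{cs})\zeta_t\rangle+\langle\zeta_t,(1-S_s)\zeta_t\rangle+o(s),$$
because $\zeta_t$ is in the domain of $P$ and $S_s\to1$ strongly. Hence $\langle\zeta_t,S_s\zeta_t\rangle$ has a right derivative at $s=0$. This derivative is odd in $\gamma$, so it is two-sided. With $z=t-\frac i4$ and $\lambda=e^{-2\pi t}$, covariance gives
$$\langle\zeta,T(-\kappa_\lambda^\gamma du^2)\zeta\rangle=e^{-2\pi t}\langle\zeta_t,T(h_\gamma)\zeta_t\rangle=e^{-2\pi z}\Phi_\gamma(z)-cm .$$
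As $\lambda\downarrow0$, this tends to $b(\gamma)=\langle\zeta,E(\gamma)\zeta\rangle$. ∎

## 6. Consequences and scope

Theorem A supplies the modular covariance assumed in the spin-statistics and charge-conjugation theorems of [2]. Theorem B supplies the half-sided modular inclusions assumed in [19, 20], and identifies their generators with the averaged null energy. Conversely, a vacuum net that violates BW cannot arise from a causal, locally covariant theory obeying the time-slice axiom and (T).

Hypothesis (T) is an assumption. We do not derive it from the split property, and we do not settle whether the split property alone implies BW, as proposed in [2]. The PCT operator acts geometrically on the wedge algebras and the dual net. It does so on the double-cone algebras themselves whenever these satisfy Haag duality.
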